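\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Convex hypersurfaces which do not become round}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the round point theorem is false for general uniformly parabolic
curvature flows, in every degree of homogeneity $\alpha\geq1$. In each odd
dimension $n\geq7$ we construct such flows with a non-spherical, strictly convex,
homothetically shrinking solution, as close to a sphere as we please and with
fixed parabolicity constants. In each dimension $n\geq3$ we construct such a flow,
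by a power of a concave function of curvature, for which an open set of strictly
convex hypersurfaces do not contract to points.
\end{abstract}

\maketitle

\section{INTRODUCTION}

This paper concerns compact, strictly convex hypersurfaces which move according to
\begin{equation}\label{flow}
\frac{\partial X}{\partial t}=-F(\kappa)^{\alpha}\nu,
\qquad X:\ S^n\times[0,T)\to\R^{n+1}.
\end{equation}
Here $\alpha\geq1$, $\nu$ is the outer unit normal of $M_t=X(S^n,t)$, and
$\kappa=(\kappa_1,\dots,\kappa_n)$ are the principal curvatures. Strict convexity
means that $\kappa$ lies in the positive cone $\Gamma_+$. The function $F$ is a
\emph{speed}: it is smooth, positive, symmetric and homogeneous of degree one, with
$\partial_iF>0$, on an open symmetric cone $\Gamma$ such that
$\Gamma_+\subset\Gamma\subset\{\sum\kappa_i>0\}$ and $\Gamma+\Gamma_+\subset\Gamma$.
We call $F$ \emph{uniformly parabolic} if the $\partial_iF$ lie between two positive
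constants on all of $\Gamma$.

The basic question, which goes back to Firey \cite{Firey}, is whether $M_t$ shrinks
to a point and becomes spherical. For $\alpha=1$ this was proved by Huisken
\cite{Huisken} for the mean curvature $H$, by Chow \cite{Chow} for the $n$th root
of the Gauss curvature $K$, and by Andrews \cite{A94,A07} for large classes of
speeds subject to convexity or concavity conditions. For $\alpha>1$ it holds for
powers of $K$ \cite{A99,AC,AGN,BCD}, and Luo, Wei, Zhang and Zhou \cite{LWZZ} have
recently proved it for the elementary symmetric functions. The homothetically
shrinking solutions are given, after scaling, by
\begin{equation}\label{soliton}
F(\kappa)^\alpha=\langle X,\nu\rangle .
\end{equation}
Gao, Li and Wang \cite{GLW} showed that compact strictly convex solutions of
\eqref{soliton} are spheres if $\alpha>1$ and $F$ is inverse concave. See
\cite{McCoy} for convex and concave speeds with $\alpha=1$.

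Several results suggest that parabolicity alone might be enough. Andrews
\cite{A10} proved that for $n=2$ and $\alpha=1$ every speed contracts strictly
convex surfaces to round points. For $n=2$ and $\alpha>1$ he obtained the same
conclusion, again for every speed, if the ratio of the principal curvatures is
initially at most $\frac{\alpha+1}{\alpha-1}$. Andrews and Chen \cite{AC} proposed
a pinching quantity for surfaces moving by arbitrary functions of curvature. In
higher dimensions, Andrews and McCoy \cite{AM} treated arbitrary speeds with
$\alpha>1$ under a pinching condition depending on $F$. Finally, the limit of
\eqref{soliton} as $\alpha\to\infty$ is the equation $F=1$, whose compact convex
solutions are spheres for every speed, by Alexandrov's theorem \cite{Alex}.

We show that there is no general theorem of this kind, even for homothetic
solutions and even close to the sphere. Write $\one=(1,\dots,1)$ and
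$U_\sigma=\{\kappa\in\Gamma_+:\ \max_i\kappa_i<(1+\sigma)\min_i\kappa_i\}$.

\begin{theorem}\label{thm:soliton}
Let $n\geq7$ be odd and let $\alpha\geq1$. There is a constant
$\Lambda=\Lambda(n,\alpha)$ with the following property. For every speed $F_0$ with
$F_0(\one)=1$ and every sufficiently small $\sigma>0$, there exist a speed $F$ and
a smooth, compact, strictly convex hypersurface $M\subset\R^{n+1}$ such that
\begin{enumerate}
\item $F=F_0$ outside $U_\sigma$, and $\Lambda^{-1}\leq\partial_iF\leq\Lambda$ in
$U_\sigma$;
\item the principal curvatures of $M$ lie in $U_\sigma$, and $M$ has no umbilic
point;
\item $M$ satisfies \eqref{soliton}, so that
$M_t=(1-(1+\alpha)t)^{1/(1+\alpha)}M$ moves by \eqref{flow}.
\end{enumerate}
\end{theorem}

Taking $F_0=H/n$ gives uniformly parabolic speeds with constants independent of
$\sigma$. So in these dimensions no pinching condition depending only on $n$,
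$\alpha$ and the parabolicity constants can force a spherical limit. The theorems
of Huisken and of Brendle, Choi and Daskalopoulos can both be destroyed by a change
of speed which is arbitrarily small in $C^0$ and bounded in $C^1$. As far as we
know, these are the first non-spherical, compact, strictly convex solutions of
\eqref{soliton} with $\alpha\geq1$.

Our second result gives a different kind of failure. It occurs for an open set of
initial data, and in every dimension greater than two.

\begin{theorem}\label{thm:neck}
Let $n\geq3$ and $\alpha\geq1$. There exist a concave, real analytic, uniformly
parabolic speed $F$, and a non-empty set $\mathcal U$ of smooth, compact, strictly
convex hypersurfaces, open with respect to the Hausdorff distance, with the
following property. For $M_0\in\mathcal U$, the maximal smooth solution of
\eqref{flow} exists for a finite time $T$ and encloses a fixed ball for all $t<T$.
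The same holds, if $p$ is large enough, for the concave speed
\begin{equation}\label{Fp}
F=\Big(\sum_{i<j}(\kappa_i+\kappa_j)^{-p}\Big)^{-1/p}
\quad\text{on}\quad\{\kappa_i+\kappa_j>0\text{ for all }i\neq j\}.
\end{equation}
\end{theorem}

Together with \cite{A10}, this shows that for $n\geq2$ the round point theorem
holds for all uniformly parabolic flows of degree one exactly when $n=2$. It also
shows that the additional hypotheses placed on concave speeds in \cite{A94,A07}
cannot simply be dropped.

The closest earlier counterexamples are those of Andrews, McCoy and Zheng
\cite{AMZ}. They found flows which lose convexity, flows with degenerate speeds
which lose smoothness, and weakly convex hypersurfaces which collapse to discs.
Their examples do not determine the final behaviour of a strictly convex
hypersurface under a uniformly parabolic flow.

To prove Theorem \ref{thm:soliton} we choose the hypersurface first and fit the
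speed to it. This strategy is due to Nadirashvili and Vl\u{a}du\c{t} \cite{NV}, who
used it to find non-classical solutions of elliptic equations. With Tkachev
\cite{NTV} they applied it to Cartan's isoparametric cubic. We use a different
function, a smoothing of the smaller singular value of a matrix with two columns,
and we must take care that the speed is smooth where principal curvatures
coincide. Theorem \ref{thm:neck} rests on the observation that the average of two
convex cross-sections can disappear sooner than either of them.

\section{PROOF OF THE THEOREMS}

For $\lambda\in\R^n$ we denote the mean of the entries by $\bar\lambda$, and the
entries in increasing order by $\lambda_{(1)}\leq\dots\leq\lambda_{(n)}$.
Inequalities between vectors hold entry by entry. Recall that a smooth function $s$
on $S^n$ is the support function of a smooth strictly convex hypersurface if
$\nabla_i\nabla_js+sg_{ij}$ is positive definite. The eigenvalues of this form at
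$z$ are then the principal radii at the point with normal $z$, where
$\langle X,\nu\rangle=s(z)$.

Put $\beta=1/\alpha\in(0,1]$, so that \eqref{soliton} becomes
$F(s^{-\beta}\kappa)=1$. If $s=1+\eps w$, then
$s^{-\beta}\kappa=\one-\eps\mu+O(\eps^2)$, where $\mu$ is the vector of eigenvalues
of $\nabla_i\nabla_jw+(1+\beta)wg_{ij}$. We therefore look for a function $w$ for
which all the vectors $\mu$ lie on one level set of an increasing symmetric
function.

\subsection{Functions of singular values}
Write $n=2k+3$ with $k\geq2$, and identify $\R^{n+1}$ with the real matrices of
size $(k+2)\times2$. A matrix $z\in S^n$ has singular values $a=\cos u$ and
$b=\sin u$ with $u\in[0,\pi/4]$, and $\cos4u=1-8\det(z^Tz)$.

Let $\EE$ be the space of smooth, even, $\frac\pi2$-periodic functions of $u\in\R$.
By Whitney's theorem on even functions \cite{Whitney}, each $w\in\EE$ is a smooth
function of $\cos4u$, and so defines a smooth function on $S^n$. Call $\tau\in\EE$
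a \emph{coordinate} if the smooth function $\tau'/\sin4u$ is everywhere negative.
Such a $\tau$ is a function of $\cos 4u$ with positive derivative on $[-1,1]$. Hence
every $\phi\in\EE$ can be written as
\begin{equation}\label{whitney}
\phi=\chi(\tau),\qquad\text{with $\chi$ smooth and }\ \chi'(\tau)=\phi'/\tau'.
\end{equation}
At $u=0$ and $u=\pi/4$ the quotient means $\phi''/\tau''$. We always extend $\chi$
smoothly to $\R$, at most doubling its $C^1$ norm.

\begin{lemma}\label{lem:radii}
For $w\in\EE$ the eigenvalues of $\nabla_i\nabla_jw+wg_{ij}$ are $r_*=w''+w$, with
multiplicity one, and
\[
r_j=w+w'\cot\big(u+\tfrac{j\pi}4\big),\qquad j=0,1,2,3,
\]
with multiplicities $k,1,k,1$ respectively.
\end{lemma}

\begin{proof}
Let $W$ be the extension of $w$ which is homogeneous of degree one. The form in
question is the restriction of $D^2W$ to the tangent space of $S^n$. By invariance
and continuity we may assume $z=\diag(a,b)$ with $a>b>0$. Then
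$DW=\diag(W_a,W_b)$, where $W_a=aw-bw'$ and $W_b=bw+aw'$. Differentiation in $u$
gives the eigenvalue $r_*$.

Since $DW$ is equivariant under $O(k+2)\times O(2)$, we have
$D^2W(Az+zB)=A\,DW+DW\,B$ for skew matrices $A$ and $B$. The last $k$ entries of
the second column therefore span an eigenspace with eigenvalue $W_b/b=r_0$, and
those of the first column one with eigenvalue $W_a/a=r_2$. The skew and the
symmetric off-diagonal matrices in the top $2\times2$ block have eigenvalues
$\frac{W_a+W_b}{a+b}=r_1$ and $\frac{W_a-W_b}{a-b}=r_3$.
\end{proof}

Set $\mu_j=r_j+\beta w$ for $j\in\{*,0,1,2,3\}$, and let $\mu(u)\in\R^n$ list these
numbers with their multiplicities. The map $\mu$ is smooth on $\R$, because $w'$
vanishes at multiples of $\pi/4$. The reflection $u\mapsto-u$ exchanges $\mu_1$
with $\mu_3$, and the reflection $u\mapsto\pi/2-u$ exchanges $\mu_0$ with $\mu_2$.
The other entries are unchanged, so any smooth symmetric function of $\mu$ belongs
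to $\EE$.

\subsection{The choice of hypersurface}
For $w=\sin u$ we have $r_2=r_*=0$. Thus $\mu_2=\beta\sin u$ increases, although
$\bar\mu$ turns out to decrease. We smooth this function at both ends of
$[0,\pi/4]$.

\begin{lemma}\label{lem:profile}
There exist $w\in\EE$ and $u_0\in(0,\pi/4)$ such that
\begin{itemize}
\item[(i)] $w'>0$ on $(0,\pi/4)$, and $w''(0)>0>w''(\pi/4)$;
\item[(ii)] $\bar\mu$ is a coordinate;
\item[(iii)] $\mu_1'>0$ and $\mu_*>\mu_1$ on $[0,u_0]$, and $\mu_2<\mu_2(u_0)$ on
$[0,u_0)$;
\item[(iv)] on $[u_0,\pi/4]$ we have $\mu_2'>0$, and $\mu_*'>0$ wherever
$\mu_*=\mu_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a smooth even function $\eta\geq0$, supported in $[-1,1]$, such that
\[
\int\eta=1,\qquad \eta''(0)<0,\qquad
\eta'(x)<0\ \text{ and }\ x\eta(x)<\beta/4\quad\text{for }0<x<1.
\]
One can take $\eta=C_m(x^2+m^{-2})^{-1/2}e^{-1/(1-x^2)}$ on $(-1,1)$ with $m$
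large, since the normalising constant $C_m$ tends to zero. Put
$\eta_\delta(u)=\delta^{-1}\eta(u/\delta)$ and
\[
w=\eta_\delta*\min\{|\sin u|,|\cos u|\}\in\EE,
\]
where $\delta>0$ will be small. On $[0,\pi/4]$ we have
\begin{equation}\label{rstar}
r_*=2\eta_\delta(u)-\sqrt2\,\eta_\delta(u-\pi/4),\qquad
(r_2\cos u)'=-r_*\sin u .
\end{equation}
We also use $\omega=\eta*|x|$ and $E=\omega'=2\int_0^x\eta$. The even function
$E/x=2\int_0^1\eta(xy)\,dy$ has negative derivative on $(0,1]$ and negative second
derivative at $0$. The same is then true of $2\eta+jE/x$ for every $j\geq1$.

\emph{The middle interval.} On $[\delta,\pi/4-\delta]$ we have $w=c\sin u$ with
$c>0$. So $r_2=r_*=0$, and $\mu_2=\mu_*=\beta w$ has positive derivative. In terms
of $b=\sin u$,
\[
\frac{n\bar\mu}c=\frac kb-\frac{2b}{1-2b^2}+n\beta b,
\qquad
\frac nc\,\frac{d\bar\mu}{db}\leq-\frac k{b^2}-\frac{2+4b^2}{(1-2b^2)^2}+2k+3 .
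\]
If $b^2\leq\frac14$, then $k/b^2\geq2k+4$. If $\frac14\leq b^2<\frac12$, then
$k/b^2\geq2k$ and the second fraction is at least $12$. In both cases $\bar\mu'<0$.

\emph{The first end.} Put $u=\delta x$. As $\delta\to0$, the function $w/\delta$
converges to $\omega$ smoothly in $x\in[-1,1]$. In the same sense
\[
w'\to E,\qquad \mu_1\to E,\qquad \delta\mu_*\to2\eta,\qquad
n\delta\bar\mu\to2\eta+kE/x,
\]
and $\mu_2/\delta\to\phi:=(1+\beta)\omega-xE$. Since $w$ and $\bar\mu$ are even,
the inequalities required in (i) and (ii) hold on $[0,\delta]$ for small $\delta$.

We have $\phi(1)=\phi'(1)=\beta$. Moreover $\omega-xE=2\int_x^1y\eta(y)\,dy$, so
\[
\phi(x)=2(1+\beta)\int_x^1y\eta(y)\,dy+\beta xE<\beta(1-x)+\beta x=\phi(1)
\quad\text{for }0\leq x<1.
\]
We can therefore choose $0<x_1<x_0<1$ with $\phi'>0$ on $[x_1,1]$ and
$\phi(x_0)>\max_{[0,x_1]}\phi$. Also $E'=2\eta$ has a positive minimum on
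$[0,x_0]$. Put $u_0=\delta x_0$. For small $\delta$ we obtain (iii), and $\mu_2'>0$
on $[u_0,\delta]$.

On $[0,\delta)$ the function $r_*$ is positive and decreasing. By \eqref{rstar},
\[
r_2(u)\cos u=\int_u^\delta r_*(y)\sin y\,dy<r_*(u)\cos u,
\]
so $\mu_*\neq\mu_2$ there.

\emph{The second end.} Put $u=\pi/4-\delta x$. Now $(1-\sqrt2\,w)/\delta\to\omega$
smoothly in $x\in[-1,1]$. Hence
\[
\sqrt2\,w'\to E,\qquad \sqrt2\,n\delta\bar\mu\to-(2\eta+E/x).
\]
This gives (i) and (ii) on $[\pi/4-\delta,\pi/4]$ for small $\delta$. On
$(\pi/4-\delta,\pi/4]$ we have $r_*<0<r_2$ by \eqref{rstar}. Thus $\mu_*\neq\mu_2$
and $\mu_2'=(r_2-r_*)\tan u+\beta w'>0$ there, which completes (iv).
\end{proof}

From now on $w$ is fixed. It depends only on $n$ and $\alpha$. Let $Z\subset\R^n$
be the compact set of all permutations of the vectors $\mu(u)$, $0\leq u\leq\pi/4$.

\begin{lemma}\label{lem:Z}
The set $Z$ has the following properties.
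\begin{itemize}
\item[(a)] If $\lambda,\lambda'\in Z$ and $\lambda\leq\lambda'$, then
$\lambda=\lambda'$.
\item[(b)] There is a smooth symmetric function $h$ on $\R^n$ with $h=0$ and
$\partial_ih>0$ on $Z$, for every $i$.
\end{itemize}
\end{lemma}

\begin{proof}
By (i) we have $\mu_3\leq\mu_2\leq\mu_1\leq\mu_0$ on $[0,\pi/4]$, with strict
inequalities in the interior. At least $k+1\geq3$ entries of $\mu$ are at most
$\mu_2$, and only the two entries $\mu_3$ and $\mu_*$ can be smaller than $\mu_2$.
Using also (iii), we find
\[
\mu_{(3)}=\mu_2\ \text{ on }[0,\pi/4],\qquad \mu_{(k+2)}=\mu_1\ \text{ on }[0,u_0].
\]

Suppose that $\lambda\leq\lambda'$ are distinct, and are permutations of $\mu(u_2)$
and $\mu(u_1)$ respectively. Then $\bar\mu(u_2)<\bar\mu(u_1)$, so $u_1<u_2$ by
(ii). Also $\mu_{(j)}(u_2)\leq\mu_{(j)}(u_1)$ for every $j$. If $u_2\leq u_0$ this
is false for $j=k+2$, by (iii). If $u_2>u_0$ it is false for $j=3$, by (iii) and
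(iv). This proves (a).

For (b), fix $v\in[0,\pi/4]$. Given a smooth function $\varphi$ on $\R$, let
$G(\lambda)=\sum_i\varphi(\lambda_i)$. By (ii) and \eqref{whitney} we can write
$G(\mu)=\chi(\bar\mu)$. Then
\[
h_v(\lambda)=G(\lambda)-\chi(\bar\lambda)
\]
is smooth and symmetric, and vanishes on all of $Z$. We choose $\varphi$ according
to $v$.

Suppose first that $0<v<\pi/4$. Let $m=\mu_1(v)$ if $v\leq u_0$, and $m=\mu_2(v)$
otherwise. By (iii) and (iv), every entry of $\mu$ which equals $m$ at $v$ has
positive derivative at $v$. Choose $\varphi$ with $\varphi'(m)=1$ and with
$\varphi'=0$ at the other values taken by entries of $\mu(v)$. Then
$(G\circ\mu)'(v)>0$, so $\chi'(\bar\mu(v))<0$. It follows that $\partial_ih_v>0$ at
$\mu(v)$ for all $i$.

If $v$ is an endpoint, choose $\varphi$ with $\varphi'=0$ and $\varphi''=1$ at every
entry of $\mu(v)$. Then $(G\circ\mu)''(v)=|\mu'(v)|^2$, which is positive because
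$\mu_1'(0)>0$ and $\mu_2'(\pi/4)>0$. So $\chi'(\bar\mu(v))\neq0$, and the partial
derivatives of $h_v$ at $\mu(v)$ are equal and non-zero. We make them positive by
changing the sign of $h_v$ if necessary.

In each case $\partial_ih_v>0$ at all points $\lambda\in Z$ with $\bar\lambda$ in an
open interval about $\bar\mu(v)$. Finitely many of these intervals cover the range
of $\bar\mu$. Let $\rho_v$ be a partition of unity on this range subordinate to
them, and put $h=\sum_v\rho_v(\bar\lambda)h_v$. On $Z$ we have $h=0$ and
$Dh=\sum_v\rho_v(\bar\lambda)Dh_v$, which proves (b).
\end{proof}

\subsection{The choice of speed}

\begin{lemma}\label{lem:extend}
There is a smooth symmetric function $f$ on $\R^n$, with $\partial_if>0$
everywhere, such that $f=0$ on $Z$ and $f(\lambda)=\bar\lambda$ outside a compact
set.
\end{lemma}

\begin{proof}
For $0<\theta<1$ let $N_\theta(v)=\max_iv_i+\theta\bar v$. We claim that
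$N_\theta(\lambda-\lambda')\geq0$ for all $\lambda,\lambda'\in Z$ if $\theta$ is
small. Otherwise there are convergent sequences $\lambda_j\neq\lambda_j'$ in $Z$
such that $(\lambda_j-\lambda_j')/|\lambda_j-\lambda_j'|$ tends to a unit vector
$v\leq0$. If the two limits are different, this contradicts Lemma \ref{lem:Z}(a).
If they are equal, then $Dh\cdot v=0$ at the limit, contradicting Lemma
\ref{lem:Z}(b).

Fix such a $\theta$ and, as in McShane's extension of Lipschitz functions, define
\[
f_1(\lambda)=\min_{\lambda'\in Z}N_\theta(\lambda-\lambda').
\]
This function is Lipschitz and symmetric, vanishes on $Z$, and has
$\partial_if_1\geq\theta/n$ almost everywhere.

Let $d$ be the distance to $Z$. There are positive constants $d_0$, $A$ and
$c\leq\theta/n$ such that $\partial_ih\geq c$ and $|h-f_1|\leq Ad$ where
$d\leq d_0$, and $|\bar\lambda-f_1|\leq Ad$ where $d\geq d_0$. Choose smooth
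functions $\xi_1,\xi_2:[0,\infty)\to[0,1]$, supported in $[0,d_0)$ and
$(d_0,\infty)$ respectively, with $\xi_1=1$ near $0$, $\xi_2=1$ near infinity, and
$|t\xi_j'(t)|\leq c/(2A)$. This is possible because $\int dt/t$ diverges at both
$0$ and $\infty$. The function
\[
f_2=f_1+\xi_1(d)(h-f_1)+\xi_2(d)(\bar\lambda-f_1)
\]
is Lipschitz and symmetric, with $\partial_if_2\geq c/2$ almost everywhere. It
equals $h$ near $Z$ and $\bar\lambda$ near infinity.

Finally, take a smooth symmetric function $\psi$ with values in $[0,1]$, equal to
$1$ near $Z$ and near infinity, and supported in an open set on which $f_2$ is
smooth. Let $f_3$ be a radial mollification of $f_2$, and put
$f=\psi f_2+(1-\psi)f_3$. Then $\partial_if\geq c/2-|D\psi|\,|f_2-f_3|$, which is
positive if the scale of mollification is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:soliton}]
For small $\eps>0$, let $M$ be the hypersurface with support function $s=1+\eps w$.
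Its principal radii are $1+\eps r_j$, so it is strictly convex and its curvatures
lie in $U_\sigma$. By Lemma \ref{lem:profile}(i) it has no umbilic point. Define
$\mu^\eps(u)\in\R^n$ by $s^{-\beta}\kappa=\one-\eps\mu^\eps$, that is,
\[
\mu^\eps_j=\eps^{-1}\big(1-(1+\eps w)^{-\beta}(1+\eps r_j)^{-1}\big).
\]
Then $\mu^\eps$ has the same symmetries as $\mu$, and converges smoothly to $\mu$
as $\eps\to0$. In particular $\bar\mu^\eps$ is a coordinate for small $\eps$.

Let $P(\lambda)=f(\lambda)-\bar\lambda$. Symmetry and homogeneity give
$\partial_iF_0(\one)=1/n$. Hence the function
\[
e_\eps=\eps^{-1}\big(F_0(\one-\eps\mu^\eps)-1\big)-P(\mu^\eps)\in\EE
\]
converges smoothly to $-\bar\mu-P(\mu)=-f(\mu)=0$. By \eqref{whitney},
$e_\eps=\chi_\eps(\bar\mu^\eps)$ with $\chi_\eps\to0$ in $C^1(\R)$. Fix a smooth,
symmetric, compactly supported function $\psi$ equal to $1$ near $Z$, and define on
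the domain $\Gamma$ of $F_0$
\[
\Phi(\kappa)=F_0(\kappa)-\eps\big(P(\lambda)+\psi(\lambda)\chi_\eps(\bar\lambda)\big),
\qquad\text{where }\lambda=\frac{\one-\kappa}\eps .
\]
For small $\eps$ we then have $\Phi(\one-\eps\mu^\eps)=1$ identically.

The function $\Phi$ agrees with $F_0$ outside a closed ball $B$ about $\one$ of
radius $O(\eps)$, and $B\subset U_\sigma$ for small $\eps$. On $B$ we have
$\partial_i\Phi(\kappa)=\partial_if(\lambda)+o(1)$ uniformly as $\eps\to0$. For
small $\eps$ these derivatives therefore lie between positive constants depending
only on $n$ and $\alpha$. Consequently $\Phi$ increases from $0$ to $\infty$, with
positive derivative, along every ray in $\Gamma$.

Define $F(\kappa)>0$ by the equation $\Phi(\kappa/F(\kappa))=1$. Then $F$ is
smooth, symmetric and homogeneous of degree one, and equals $F_0$ outside
$U_\sigma$. With $\hat\kappa=\kappa/F(\kappa)$,
\[
\partial_iF(\kappa)=\frac{\partial_i\Phi(\hat\kappa)}{\hat\kappa\cdot D\Phi(\hat\kappa)} .
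\]
If $\hat\kappa\in B$, this lies between positive constants depending only on $n$
and $\alpha$. If $\hat\kappa\notin B$ it equals $\partial_iF_0(\kappa)$, which is
positive, and lies in $[\frac1{2n},\frac2n]$ on $U_\sigma$ when $\sigma$ is small.
So $F$ is a speed satisfying (1). On $M$ we have $F(s^{-\beta}\kappa)=1$, which is
\eqref{soliton}.
\end{proof}

\subsection{Failure to contract to a point}
We turn to Theorem \ref{thm:neck}, for which we use fresh notation. Let $n\geq3$
and $\alpha\geq1$. We extend each speed by zero outside $\Gamma$, obtaining a
non-decreasing function on $\R^n$. The speeds we consider are close to
$\kappa_{(1)}+\kappa_{(2)}$, the function which Ambrosio and Soner \cite{AS} used to
describe mean curvature flow of surfaces in higher codimension.

\begin{proposition}\label{prop:neck}
There exist $\eps>0$ and a set $\mathcal U$, depending only on $n$ and $\alpha$,
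such that the conclusion of Theorem \ref{thm:neck} holds for every speed with
\begin{equation}\label{close}
\big|F(\kappa)-\max\{\kappa_{(1)}+\kappa_{(2)},0\}\big|\leq\eps|\kappa|
\qquad\text{for all }\kappa\in\R^n.
\end{equation}
\end{proposition}

We follow the familiar argument for a dumbbell (see \cite{Grayson}), with one outer
and two inner barriers. The new point is that a convex body fits between them.

A smooth solution which is initially embedded stays embedded. Indeed, if two sheets
come close, the segment joining their nearest points is normal to both. It cannot
lie inside the enclosed region, since the mean curvatures at its ends would then
have non-positive sum. So it lies outside, and its ends move apart. Let $\Omega_t$
be the compact region bounded by $M_t$.

Call a family of smoothly bounded closed regions an \emph{inner barrier} if the
inward normal velocity of its boundary is greater than $F^\alpha$, and an
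\emph{outer barrier} if this velocity is less than $F^\alpha$. Comparison of
curvatures at a first point of contact shows that a compact inner barrier which
starts in the interior of $\Omega_0$ stays in $\Omega_t$. Likewise $\Omega_t$ stays
in an outer barrier if it starts in its interior.

\begin{proof}[Proof of Proposition \ref{prop:neck}]
\emph{Cross-sections.} Let $t_0=(6\alpha2^\alpha)^{-1}$ and
$b(t)=\frac18\max\{1-t/t_0,0\}$. For $0\leq\theta\leq\frac12$ let $\rho$ solve
\[
\rho'=-(\rho-2b+2\theta)^{-\alpha},\qquad\rho(0)=1.
\]
On $[0,t_0]$ we have $\rho>\frac34$, since $|\rho'|\leq2^\alpha$ while this holds.
If $\theta=0$, then $(\rho^{1+\alpha})'<-(1+\alpha)$ on $[0,t_0)$. We can therefore
fix $\theta>0$ so small that $(\rho(t_0)+2\theta)^{1+\alpha}<1-(1+\alpha)t_0$. After
time $t_0$ the function $(\rho+2\theta)^{1+\alpha}$ has derivative $-(1+\alpha)$.
So $\rho$ reaches $-\theta$ at a time
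\[
T_1<\frac1{1+\alpha}.
\]
Fix $\gamma>1$ with $\gamma(1+\alpha)T_1<1$, and put
$R(t)=(1-\gamma(1+\alpha)t)^{1/(1+\alpha)}$. This is positive on $[0,T_1]$.

For $z\in S^{n-1}$ let $q=1-z_1^2$ and $s(z,t)=\rho-bq$. The eigenvalues of
$\nabla_i\nabla_js+sg_{ij}$ are $r=\rho-2b+3bq$, once, and $r-2bq$, with
multiplicity $n-2$. On $[0,t_0]$ they are at least $\frac12$ and differ by at most
$\frac14$, and afterwards both equal $\rho$. We claim that
\begin{equation}\label{section}
-\partial_ts=(\rho-2b+2\theta)^{-\alpha}+b'q\leq(r+2\theta)^{-\alpha}\leq\theta^{-\alpha}
\end{equation}
on each of $[0,t_0]$ and $[t_0,T_1]$. On the second interval this is immediate. On
the first, the mean value theorem gives
\[
(\rho-2b+2\theta)^{-\alpha}-(r+2\theta)^{-\alpha}\leq3\alpha2^{\alpha+1}bq
\leq\frac q{8t_0}=-b'q .
\]

Write points of $\R^{n+1}$ as $(x,y)\in\R^n\times\R$, and put
\[
\zeta(y,t)=\tfrac12\zeta_0\,e^{C(t-T_1)}\cosh y .
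\]
Then $|\zeta_y|\leq\zeta=\zeta_{yy}$ and $\zeta_t=C\zeta$. Below we first choose
$\zeta_0\leq\min\{\theta,\frac12R(T_1)^2\}$ and $\eps\leq\frac12$ small, and then
$C$ large. All these choices depend only on $n$ and $\alpha$.

\emph{The outer barrier.} Let
\[
O_t=\{(x,y):\ x\cdot z\leq s(z,t)+\zeta(y,t)\text{ for all }z\in S^{n-1}\}.
\]
Since $\rho(T_1)+\zeta(0,T_1)<0$, there is a first time $T_0\in(t_0,T_1)$ at which
$\rho+\zeta(0,\cdot)$ vanishes. The set $O_{T_0}$ meets $\{y=0\}$ in a single
point. For $t<T_0$ the boundary of $O_t$ is smooth. With $v=(1+\zeta_y^2)^{1/2}$,
its inward velocity is $(-\partial_ts-C\zeta)/v$, and its principal curvatures in
increasing order are
\[
-\frac\zeta{v^3},\qquad\frac1{(r+\zeta)v},\qquad
\frac1{(r-2bq+\zeta)v}\quad(n-2\text{ times}).
\]

Where $\zeta\leq\zeta_0$ we have $0<r+\zeta\leq2$ and
$|\kappa|\leq2\sqrt n/(r+\zeta)$. So \eqref{close} gives
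\[
F\geq\frac{1-3\zeta_0-2\sqrt n\,\eps}{r+\zeta}>\frac1{r+2\theta},
\]
provided that $1-3\zeta_0-2\sqrt n\,\eps>2/(2+\theta)$. By \eqref{section} the
velocity is then less than $F^\alpha$. Where $\zeta\geq\zeta_0$ the velocity is
negative, provided that $C\zeta_0>\theta^{-\alpha}$. Thus $O_t$ is an outer barrier
on $[0,t_0]$ and on $[t_0,T_0)$.

\emph{The inner barriers.} For $0\leq t\leq T_1$ let $I_t=\{\Theta\leq0\}$, where
\[
\Theta=x_1^2+x_2^2+2(x_3^2+\dots+x_n^2)+\zeta(y,t)-R(t)^2 .
\]
These are smooth compact convex bodies, and they all contain a fixed ball about the
origin. The inward velocity of the boundary is
$(2\gamma R^{1-\alpha}+C\zeta)/|D\Theta|$. The numbers $|D\Theta|\kappa_i$ are the
eigenvalues of the restriction of $D^2\Theta=\diag(2,2,4,\dots,4,\zeta)$ to the
tangent space. Since $\zeta\leq1$ on $I_t$, interlacing gives
$|D\Theta|\kappa_{(2)}\leq2$ and $|D\Theta|\,|\kappa|\leq4\sqrt n$.

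At a boundary point with $\zeta\leq\zeta_0$ we have
$|D_x\Theta|^2\geq4(R^2-\zeta)\geq4\zeta$. Testing with the tangent vector
$(-\zeta_yD_x\Theta/|D_x\Theta|^2,1)$ then gives $|D\Theta|\kappa_{(1)}\leq2\zeta$.
Using \eqref{close} and $\alpha\geq1$, we find
\[
|D\Theta|F^\alpha\leq\big(2+2\zeta_0+4\sqrt n\,\eps\big)^\alpha
\big(4(R^2-\zeta_0)\big)^{\frac{1-\alpha}2}<2\gamma R^{1-\alpha}
\]
on $[0,T_1]$, if $\zeta_0$ and $\eps$ are small enough.

At a boundary point with $\zeta\geq\zeta_0$ we have $\cosh y\geq2$, so
$|D\Theta|\geq|\zeta_y|\geq\zeta_0/2$. Since $F\leq2|\kappa|$,
\[
|D\Theta|F^\alpha\leq(8\sqrt n)^\alpha(\zeta_0/2)^{1-\alpha}<C\zeta_0
\]
if $C$ is large enough. Thus $I_t$ is an inner barrier.

Let $I_t^+$ be the translate of $I_t$ by $L$ in the $y$ direction. Let $I_t^-$ be
obtained from $I_t$ by exchanging $x_2$ and $x_3$ and translating by $-L$. Both are
inner barriers.

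\emph{The initial hypersurfaces.} We claim that for large $L$ the convex hull $Q$
of $I_0^+\cup I_0^-$ lies in the interior of $O_0$. Define $\ell>0$ by
$\zeta(\ell,0)=1$. Points of $I_0^\pm$ have $|y\mp L|\leq\ell$, and their $x$
components lie in an ellipsoid with support function $s_\pm$, where
\[
s_+=\sqrt{1-\tfrac12(q-z_2^2)},\qquad s_-=\sqrt{1-\tfrac12(q-z_3^2)} .
\]
Since $z_2^2+z_3^2\leq q$,
\[
\tfrac12(s_++s_-)\leq1-\tfrac18(2q-z_2^2-z_3^2)\leq1-\tfrac18q=s(\cdot,0).
\]
A point of $Q$ has the form $(x,y)=\lambda p_++(1-\lambda)p_-$, with
$p_\pm\in I_0^\pm$ and $0\leq\lambda\leq1$. If $|y|\geq\ell$, then
$x\cdot z\leq1<s(z,0)+\zeta(y,0)$. If $|y|\leq\ell$, then
$|\lambda-\frac12|\leq\ell/L$, and so
\[
x\cdot z\leq\lambda s_++(1-\lambda)s_-\leq s(z,0)+\ell/L<s(z,0)+\zeta(y,0)
\]
as soon as $L>\ell/\zeta(0,0)$. This proves the claim.

Let $\mathcal U$ consist of the smooth, compact, strictly convex hypersurfaces which
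lie in the interior of $O_0$ and enclose a neighbourhood of $Q$. This set is
non-empty, and open in the Hausdorff distance. For $M_0\in\mathcal U$ we have
\[
I_t^+\cup I_t^-\subset\Omega_t\subset O_t\qquad\text{for }t<\min\{T,T_0\}.
\]
If $T>T_0$, these inclusions also hold at $T_0$. The interior of $\Omega_{T_0}$ is
then a connected open set which has points on both sides of $\{y=0\}$, and meets
this hyperplane in at most one point. This is impossible. Hence $T\leq T_0$, and
for all $t<T$ the region $\Omega_t$ contains fixed balls about $(0,L)$ and
$(0,-L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neck}]
On its cone, the speed \eqref{Fp} lies between
$\binom n2^{-1/p}(\kappa_{(1)}+\kappa_{(2)})$ and $\kappa_{(1)}+\kappa_{(2)}$. So it
satisfies \eqref{close} for large $p$.

For a uniformly parabolic example, let $l_{ij}=2\bar\kappa-\kappa_i-\kappa_j$ and
define on $\R^n\setminus\{0\}$
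\[
G=\Big(2+\frac\eps2\Big)\bar\kappa-\frac12\bigg(\sum_{i<j}
\Big(l_{ij}+\sqrt{l_{ij}^2+|\kappa|^2/p}\,\Big)^p\bigg)^{1/p}.
\]
This function is analytic, symmetric and homogeneous of degree one. It is concave,
because an $\ell^p$ norm of positive convex functions is convex. Since
$\sum_{i<j}l_{ij}=0$, we have $\max_{i<j}l_{ij}\geq0$. As $p\to\infty$, therefore,
$G$ converges uniformly on the unit sphere to
\[
\Big(2+\frac\eps2\Big)\bar\kappa-\max_{i<j}l_{ij}
=\kappa_{(1)}+\kappa_{(2)}+\frac\eps2\bar\kappa .
\]

Concavity and homogeneity give $G(\lambda)\leq DG(\kappa)\cdot\lambda$ for all
$\kappa,\lambda\neq0$. Taking $\lambda$ to be the $i$th basis vector, we obtain
$\partial_iG\geq\eps/(4n)$ for large $p$. The derivatives are bounded above by
homogeneity. Taking $\kappa=\one$ shows that $\Gamma=\{G>0\}$ lies in
$\{\bar\kappa>0\}$. The restriction $F$ of $G$ to $\Gamma$ is thus a concave,
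analytic, uniformly parabolic speed, and it satisfies \eqref{close} for large $p$.
Proposition \ref{prop:neck} completes the proof.
\end{proof}

\section{REMARKS AND EXTENSIONS}

\begin{remark}
The hypersurface in Theorem \ref{thm:soliton} has no umbilic point, so it remains a
solution of \eqref{soliton} if $F$ is changed in a sufficiently thin cone about
$\one$. Multiplying a speed by a constant only rescales the solutions. We can
therefore apply the theorem again, with $F/F(\one)$ in place of $F_0$. By
repetition, a single uniformly parabolic flow can have arbitrarily many strictly
convex homothetic solutions, all with different pinching ratios.
\end{remark}

\begin{remark}
The speeds in Theorem \ref{thm:neck} vanish on $\partial\Gamma$, and the minimum of
the speed does not decrease along \eqref{flow}. So the solutions do not stop merely
because their curvatures reach a finite point of $\partial\Gamma$. For $p=1$ the
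function \eqref{Fp} is the speed used by Brendle and Huisken \cite{BH} for
two-convex hypersurfaces. Our argument needs $p$ to be large, and says nothing
about that flow.
\end{remark}

\begin{remark}
The restriction on $n$ in Theorem \ref{thm:soliton} comes from $n=2k+3$ and the
condition $k\geq2$, which keeps $\mu_{(3)}$ equal to $\mu_2$ as $\mu_*$ passes
through it. We do not know whether non-spherical strictly convex solutions of
\eqref{soliton} with $\alpha\geq1$ exist in the other dimensions $n\geq2$, and we
make no claim that those found here are stable. The question behind \cite{AC}, of
which speeds of degree greater than one make all strictly convex \emph{surfaces}
round, is not settled by our results. They show that a proof covering all uniformly
parabolic speeds would have to use the dimension in an essential way.
\end{remark}

\end{document}
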